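# Edge Universality for Inhomogeneous Random Matrices under a Bubble Condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study real symmetric and complex Hermitian matrices with independent centered entries whose variances form a Markov matrix. We prove GOE/GUE edge universality, about an explicit shifted edge, when the rows of the Green function of this chain have squared $\ell^2$ norm $o(N^{-1/3})$, the sparsity parameter is $o(N^{-1/3})$, and the local edge shift is nearly constant. The entries need not be symmetrically distributed, and the edge eigenvectors are shown to be asymptotically Gaussian. Together with a version for finite-rank deformations, this contains the theorem of Liu and Zou, which requires symmetric entries and variances $o(N^{-2/3})$. For homogeneous models the Green function condition cannot be relaxed to $O(N^{-1/3})$. Applications include:

1. band matrices with general entries in every dimension, at bandwidth $W\gg L^{1-d/6}$ for $d\le3$ and $W\gg L^{1/3}$ for $d\ge5$;
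2. random signings of regular expanders of degree $\gg N^{1/3}$.

## 1 Introduction

### 1.1 Inhomogeneous random matrices

Consider a self-adjoint $N\times N$ matrix with independent centered entries whose variances sum to one in every row. Wigner matrices, band matrices, sparse matrices and random signings of regular graphs all have this form. The variances define a random walk, and mean-field behavior at the spectral edge is expected when this walk mixes quickly.

Liu and Zou [LZ25] proved such a statement for symmetrically distributed entries under a Short-to-Long Mixing condition. That condition forces every variance to be $o(N^{-2/3})$ and keeps the edge at $2$. They asked whether universality persists once the edge is allowed to move, whether symmetry is needed, and whether the edge eigenvectors are delocalized [LZ25, Section 7.2]. We address all three through the following question.

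> *For which variance profiles do the largest eigenvalues have Tracy–Widom fluctuations about a deterministic point?*

### 1.2 Model and main results

**Definition 1.1 (Inhomogeneous random matrices).** Let $H=(\sigma_{xy}\xi_{xy})_{x,y\in[N]}$ be real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$), and let $X=H+Q\Lambda Q^*$. We assume the following.

- **(A1)** The $\xi_{xy}$, $x\le y$, are independent and centered, with $\mathbb E\xi_{xx}^2=2/\beta$. For $x\ne y$ we have $\mathbb E|\xi_{xy}|^2=1$, and also $\mathbb E\xi_{xy}^2=0$ if $\beta=2$. For some $\theta=\theta_N\ge1$, all $x,y$ and all $k\ge2$, we have $\mathbb E|\xi_{xy}|^{2k}\le\theta^{k-1}(2k-1)!!$.
- **(A2)** $P=(\sigma_{xy}^2)$ is a symmetric irreducible Markov matrix.
- **(A3)** $Q$ is a deterministic $N\times r$ matrix with orthonormal columns, real if $\beta=1$. The rank $r$ is fixed and $\Lambda=\mathrm{diag}(a_1,\dots,a_r)$ is real.

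Write $p_l(x,y)=(P^l)_{xy}$, let $1=\mu_1>\mu_2\ge\dots\ge\mu_N$ be the eigenvalues of $P$, and let $J$ have all entries $1/N$. The Green function of the chain is $\Theta=\Theta(1)$, where
$$\Theta(u)=(P-J)\big(I-u(P-J)\big)^{-1}.$$
For an aperiodic chain, $\Theta=\sum_{l\ge1}(P^l-J)$. Let $t_{\rm mix}\le\infty$ be the least $l\ge1$ with $\max_x\sum_y|p_l(x,y)-1/N|\le1/2$. Put
$$c_{xy}=\mathbb E|H_{xy}|^4-(4-\beta)P_{xy}^2,\qquad c_x=\sum_{y\ne x}c_{xy},\qquad c'_x=\mathbb EH_{xx}^3,$$
and let bars denote averages over $x$. The shifted edge and its spatial oscillation are
$$E_N=2+\bar c+\bar c'+\frac{2-\beta}N\operatorname{Tr}\Theta,$$
$$\Delta=\max_x\Big(|c_x-\bar c|+|c'_x-\bar c'|+(2-\beta)\sum_{l\ge1}\big|p_l(x,x)-\tfrac1N\operatorname{Tr}P^l\big|\Big).$$
We call the model *homogeneous* if $c_x$, $c_x'$ and all $p_l(x,x)$ are independent of $x$.

**Definition 1.2 (Conditions on the profile).**

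- **(C1) Sparsity:** $\varrho:=\theta\max_{x,y}P_{xy}=o(N^{-1/3})$.
- **(C2) Bubble condition:** $\mathcal B:=\max_x\sum_y\Theta_{xy}^2=o(N^{-1/3})$.
- **(C3) Flatness:** $(t_{\rm mix}\wedge N^{1/3})\,\Delta=o(N^{-1/3})$.

Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $H$, with orthonormal eigenvectors $\mathbf u_i$. Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_\beta$ point process, the edge limit of the GOE/GUE [RRV].

**Theorem 1.3 (Edge universality).** *Assume (C1)–(C3). For every fixed $k$,*
$$\Big(N^{2/3}(\lambda_i-E_N),\ N\,Q^*\mathbf u_i\mathbf u_i^*Q\Big)_{i\le k}\ \Longrightarrow\ (\mathfrak a_i,\ \gamma_i\gamma_i^*)_{i\le k}.$$
*Here the $\gamma_i$ are independent standard Gaussian vectors in $\mathbb R^r$ ($\beta=1$) or $\mathbb C^r$ ($\beta=2$), independent of $(\mathfrak a_i)$.*

**Theorem 1.4 (Deformations).** *Assume (C1)–(C3) and $N^{1/3}(a_j-1)\to\tau_j\in[-\infty,\infty)$ for each $j$. Assume also that either $\limsup a_j<1$ for all $j$, or*

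- **(C4)** $\varrho+\max_x|\Theta_{xx}|=o(N^{-2/3})$.

*Then $\big(N^{2/3}(\lambda_i(X)-E_N)\big)_{i\le k}$ has the same limit law as for the GOE/GUE with the same deformation.*

These limits are the laws of [BV]. A hypothesis like (C4) is natural for critical spikes, since a spike along $e_1$ has effective strength $a_1+H_{11}$.

Say that $H$ has an *Airy edge* if, for some deterministic $E_N'$, we have $(N^{2/3}(\lambda_i-E_N'))_{i\le k}\Rightarrow(\mathfrak a_i)_{i\le k}$ for all $k$.

**Theorem 1.5 (Sharpness).**

*(i) Let the model be homogeneous, and assume (C1) and $\mathcal B=O(N^{-1/3})$. Then $H$ has an Airy edge if and only if (C2) holds, that is,*
$$\sum_{i\ge2}\frac{\mu_i^2}{(1-\mu_i)^2}=o(N^{2/3}).$$

*(ii) If the entries are Gaussian and $P$ has $O(N^{4/3})$ nonzero entries, then $H$ does not have an Airy edge.*

**Remark 1.1.** Theorem 1.4 contains [LZ25, Theorem 1.3]. Besides symmetry, that theorem assumes
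$$\sum_{l\le t_N}p_l(x,y)=O(t_N/N),\qquad |Np_l(x,y)-1|\le0.1\quad(l\ge t_N),\qquad \theta t_N\ll N^{1/3}.$$
Since $P^{l+l'}-J=(P^l-J)(P^{l'}-J)$, the second bound improves to $10^{-\lfloor l/t_N\rfloor}$. Hence $\varrho$, $\max|\Theta_{xy}|$, $\Delta$ and $E_N-2$ are all $O(\theta t_N/N)=o(N^{-2/3})$, and (C1)–(C4) follow.

**Remark 1.2.** Condition (C3) is often automatic. We have $\Delta=0$ for complex Gaussian entries with any profile, and for every homogeneous model. If $t_{\rm mix}=O(1)$, then $\max_{i\ge2}|\mu_i|\le1-c$. This gives $\mathcal B+\Delta=O(\varrho)$, so (C1) alone suffices.

**Remark 1.3.** Theorem 1.5 falls short of a complete characterization. Outside case (ii), we do not exclude an Airy edge when $N^{1/3}\mathcal B\to\infty$.

### 1.3 Previous results

**Inhomogeneous and band matrices.** Sodin [Sod] found the threshold $W=L^{5/6}$ in one dimension. For unimodular entries and a Gaussian profile, Liu and Zou [LZ24] proved universality about a shifted edge when $W\gg L^{1-d/6}$ and $d<4$, and when $W\ge L^{1/3+\epsilon}$ and $d\ge4$. Together with [LZ25], this is the closest earlier work.

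The sequel [LZ26] treats critical and subcritical profiles. It retains symmetry, and at the Tracy–Widom scale it requires variances $O(N^{-2/3})$. Non-symmetric entries are treated in [GHLZ] at the level of the law of large numbers. Edge eigenvectors are known to be delocalized for Gaussian block band matrices with $d\le2$ [YY], and Gaussian for generalized Wigner matrices [BY].

**Sparse matrices.** For $P=J$, Lee and Schnelli [LS] obtained the shift $\bar c$ and the Tracy–Widom law when $\theta\le N^{2/3-\epsilon}$. Huang, Landon and Yau [HLY] showed that Gaussian fluctuations appear at $\theta\asymp N^{2/3}$, which is the threshold in (C1).

**The method of moments.** Our diagrams descend from those of [Sos, FS, Sod, LZ25]. A combinatorial treatment of Wigner matrices with non-symmetric entries appears in [Ban].

### 1.4 Key contributions

1. **An exact renormalized expansion for arbitrary entries.** Four local patterns are absorbed into a corrected Dyson equation, and odd moments are kept. The quartic correction comes from [LS, LZ24], and the removal of tadpoles from [LZ24].
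2. **Power counting with two spanning trees.** One spanning tree, as in [LZ25], needs entrywise bounds on $\Theta$. Two trees and the Cauchy–Schwarz inequality need only $\mathcal B$. The matroid union theorem then shows that the four patterns are the only divergent ones.
3. **A count of all diagrams at once.** We compare with a small random matrix, following an idea of Bandeira and van Handel [BvH]. A skewed law, similar to one used in [GHLZ], accounts for edges of odd multiplicity.

The name "bubble condition" is borrowed from the theory of self-avoiding walks. The sum in Theorem 1.5 is of Altshuler–Shklovskii type; compare [EK].

### 1.5 Structure of this paper

Section 2 derives the expansion and Section 3 bounds its terms. Theorems 1.3, 1.4 and 1.5 are proved in Sections 4, 5 and 6. Section 7 gives applications.

**Notation.** Put $n=N^{1/3}$ and
$$\delta=n\big(\varrho+\mathcal B+(t_{\rm mix}\wedge n)\Delta\big)+1/n.$$
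Conditions (C1)–(C3) say that $\delta\to0$. Sections 2 and 3 assume only that $\delta$ is bounded and $N$ is large. Constants may depend on this bound and on the number of factors in a moment. Vectors act as diagonal matrices, and $\|\cdot\|_\infty$ is the maximum norm. A superscript $0$ refers to the GOE/GUE, for which $P=J$ and $E_N=2$.

## 2 A renormalized diagram expansion

### 2.1 The corrected Dyson equation

By (A1) and the Cauchy–Schwarz inequality,
$$\mathbb E|H_{xy}|^k\le k^{k/2}\varrho^{k/2-1}P_{xy}\qquad(k\ge2).\tag{2.1}$$
If $|u|\le1$ and $\operatorname{Re}u\ge0$, then $|1-u\mu|\ge(1-\mu)/2$ for $\mu\in[-1,1]$. The spectral theorem and $\Theta(0)=P-J$ give, for such $u$,
$$\sum_y|\Theta(u)_{xy}|^2+|\partial_u\Theta(u)_{xx}|+|\Theta(u)_{xx}|\le C\delta/n.\tag{2.2}$$

For $\kappa=K/n\in[1/n,1]$ define
$$B=\frac\delta n+\frac1{N\kappa^2},\qquad g=\frac B\kappa=\frac\delta K+\frac1{K^3},\qquad v=1-\frac\kappa2,\qquad w=\sum_{l\ge1}v^{l-1}P^l.\tag{2.3}$$
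We have $w=2J/\kappa+\Theta(v)$ and $w=P+vPw$. Using (2.2) and $\sum_yP_{xy}^2\le\varrho\le B$, we obtain
$$\sum_yw_{xy}\le C/\kappa,\qquad\sum_yw_{xy}^2\le CB,\qquad w_{xy}\le CB.\tag{2.4}$$
More precisely, $w_{xy}\le C\sqrt{\varrho B}$. It also follows that
$$\sum_{l\ge1}l\,v^{l-1}p_l(x,x)=(w+vw^2)_{xx}\le CB.\tag{2.5}$$

A *motif* at $x$ is one of the following weighted walks.

- **(M1)** The walk $x,y,x$, with weight $P_{xy}$.
- **(M2)** For $\beta=1$ only: a closed walk $x=x_0,\dots,x_l=x$, $l\ge1$, run twice, with weight $\prod_{i=1}^lP_{x_{i-1}x_i}$.
- **(M3)** The walk $x,y,x,y,x$ with $y\ne x$, with weight $c_{xy}$.
- **(M4)** The walk $x,x,x,x$, with weight $c'_x$.

Given a vector $m$, multiply each weight by the values of $m$ at the interior positions of the walk, and sum over motifs at $x$. The result is $\Sigma_x=(Pm)_x+T_x(m)$, where
$$T_x(m)=(2-\beta)\,m_x\sum_{l\ge1}\big(P(m^2P)^{l-1}\big)_{xx}+m_x\sum_{y\ne x}c_{xy}m_y^2+c'_xm_x^2.$$
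The equation
$$1/m_x=z-(Pm)_x-T_x(m)\tag{2.6}$$
has a unique solution $m=z^{-1}+\cdots$ in formal power series in $1/z$. We use the parametrization
$$z=\alpha_0+(1+\alpha_1)\zeta,\qquad\zeta=\omega+1/\omega,\qquad\alpha_0=\bar c',\qquad2\alpha_1=E_N-2-\bar c'.$$
Thus $\omega=1$ corresponds to $z=E_N$, and $\alpha_0,\alpha_1=O(\delta/n)$. Put $\widetilde H=(H-\alpha_0)/(1+\alpha_1)$.

**Lemma 2.1.** *There is a constant integer $K_0$ such that $m$ extends analytically to $|\omega|\le1-K_0/n$. With $\kappa=1-|\omega|$, we have there*
$$\|m-\omega\|_\infty\le CB,\qquad\|m\|_\infty\le v,\qquad g\le1.$$
*If also $|1-\omega|\le1/10$, then $\|m-m^0\|_\infty\le C\delta/n$.*

*Proof.* Write $m=\omega(1+\psi)$ and $u=\omega^2$. Equation (2.6) becomes
$$\psi=\Psi(\psi):=(I-uP)^{-1}\Big[\mathsf r+\frac{\psi^2}{1+\psi}+\omega\big(T(m)-T(\omega\mathbf 1)\big)\Big],$$
where
$$\mathsf r_x=c_xu^2+c'_x\omega u+(2-\beta)\sum_{l\ge1}u^lp_l(x,x)-\alpha_0\omega-\alpha_1(1+u).$$
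The vector $\mathsf r-\bar{\mathsf r}$ has mean zero and norm at most $\Delta$. Its image under $(I-uP)^{-1}$ therefore has norm at most $C(t_{\rm mix}\wedge n)\Delta$. The mean is
$$\bar{\mathsf r}=\frac{(2-\beta)u}{N(1-u)}+\Big\{\bar c\Big(u^2-\frac{1+u}2\Big)+\bar c'\omega(u-1)+\frac{2-\beta}N\operatorname{Tr}\Big(u\Theta(u)-\frac{1+u}2\Theta\Big)\Big\}.$$
The term in braces is $O(|1-u|\delta/n)$. For $\operatorname{Re}u\ge0$ this follows from (2.2). For $\operatorname{Re}u<0$ we have $|1-u|\ge1$, and positivity of $\operatorname{Tr}P^l$ gives
$$\tfrac1N|\operatorname{Tr}u\Theta(u)|\le\tfrac1N|\operatorname{Tr}\Theta(|u|)|+\tfrac2{N\kappa}\le C\delta/n.$$
Consequently
$$\Psi(0)=\frac{(2-\beta)u}{N(1-u)^2}+O(\delta/n)=O(B).\tag{2.7}$$

By (2.1) and (2.5), $T$ is $CB$-Lipschitz on $\|m\|_\infty\le v$. Also $(I-uP)^{-1}$ has $\ell^\infty$ operator norm at most $1/\kappa$. So $\Psi$ is $C(c_0+g)$-Lipschitz on the ball $\|\psi\|_\infty\le c_0\kappa$.

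For $c_0$ small and $K_0$ large, $\Psi$ is a $\frac12$-contraction of this ball, and its fixed point is $O(B)$. The fixed point is a uniform limit of analytic iterates, hence analytic. It agrees with the formal solution by uniqueness.

For the last claim, note that $m^0=\omega(1+\psi^0)$ is a constant vector. On constant vectors $a\mathbf 1$,
$$(T-T^0)_x=c_xa^3+c'_xa^2+(2-\beta)a\,\Theta(a^2)_{xx}.$$
By (2.2), this has derivative $O(\delta/n)$ between $a=\omega$ and $a=m^0$. Together with (2.7) this gives $\Psi(\psi^0)-\psi^0=O(\delta/n)$. The contraction property completes the proof. ∎

### 2.2 Graphical expansion of mixed moments

Let $G=(z-H)^{-1}$, viewed as a formal series. An *observable* is one of $\operatorname{Tr}G$, $q^*G^2q$ and $q^*Gq$, where $q$ is a unit vector. Each observable has its own $z$ and $q$.

To each factor $G$ attach a *strand*, that is, a directed path of length at least $0$. We call its edges *steps* and its vertices *positions*. In a trace, the two ends of the strand are identified. In $q^*G^2q$, the end of the first strand is identified with the start of the second. These identifications are called *ties*, and the remaining strand ends are *terminals*.

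**Definition 2.2 (Diagrams).** A *gluing* partitions the steps into pairs, called *light edges*, and sets of at least three steps, called *heavy edges*. The steps of each edge are laid on top of one another:

- the two steps of a light edge are laid antiparallel or, if $\beta=1$, possibly parallel;
- the steps of a heavy edge are either laid in arbitrary directions between two distinct vertices, or closed into a single loop.

This produces a multigraph $(V,E)$, in which positions are identified only when the ties and edges force it. Distinct heavy edges may not have the same set of endpoints.

A gluing *contains a motif* if some interval of steps in one strand is of one of these forms:

- an antiparallel light edge (M1);
- $2l$ steps in which the $i$-th and $(l+i)$-th form a parallel light edge for each $i\le l$ (M2);
- a non-loop heavy edge with four steps (M3);
- a heavy loop with three steps (M4).

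A vertex is *plain* if it contains no strand end and meets no heavy edge. A *diagram* is a gluing with no motif and no plain vertex of degree $2$.

A plain vertex of degree $1$ would give (M1). So all plain vertices of a diagram have degree at least $3$.

A labeling $\eta:V\to[N]$ is *admissible* if distinct heavy edges receive distinct unordered pairs of labels, and each non-loop heavy edge receives two different labels. Let $k_e$ be the number of steps on the edge $e$.

**Proposition 2.3.** *As a formal series, the expectation of a product of observables equals $\sum_\Gamma F_\Gamma$, summed over diagrams, where*
$$F_\Gamma=\sum_{\eta\ \rm admissible}\ \prod_{{\rm positions}\ a}m_{\eta(a)}\prod_{{\rm terminals}\ a}q^\#_{\eta(a)}\prod_{e\ \rm light}(S_e)_{\eta(e)}\prod_{e\ \rm heavy}\tilde{\mathsf h}_e(\eta).$$
*Here each $m$ is evaluated at the variable of its strand, and $q^\#$ is $q$ or $\bar q$. For a light edge whose two steps carry $m$ and $m'$, the kernel is $S_e=\sum_{l\ge1}P(mm'P)^{l-1}$. The heavy weights do not depend on $z$ and satisfy*
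$$|\tilde{\mathsf h}_e(\eta)|\le(Ck_e)^{k_e/2}\varrho^{k_e/2-1}P_{\eta(e)}.\tag{2.8}$$
*Replacing a factor $G$ by $G-m$ restricts its strand to positive length.*

*Proof.* **Step 1: Counterterms.** By (2.6), $G=\sum_{j\ge0}m\big((H-\Sigma)m\big)^j$. Expand each $\Sigma$ into motifs. Then $G_{xy}$ is a sum over walks from $x$ to $y$ in which some disjoint intervals are *marked* as motifs. Each position carries a factor $m$, each marked motif carries minus its weight, and each unmarked step $i$ carries its entry $H_i$.

**Step 2: Expectation.** A *pairing* $\pi$ is a collection of disjoint pairs of steps, not necessarily covering all steps. Each pair is declared antiparallel (steps $xy,yx$) or, if $\beta=1$, parallel (steps $xy,xy$). Let $P^\pi$ be the product of $P_{xy}$ over the pairs. For a set $b$ of steps on one unordered pair $\{x,y\}$, define
$$\mathsf h(b)=\sum_{\pi\ {\rm in}\ b}(-1)^{|\pi|}P^\pi\,\mathbb E\prod_{i\in b\setminus\pi}H_i.$$
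Inclusion–exclusion gives $\mathbb E\prod_{i\in b}H_i=\sum_\pi P^\pi\mathsf h(b\setminus\pi)$. We apply this to the unmarked steps on each $\{x,y\}$, using independence.

By (A1), $\mathsf h(\emptyset)=1$ and $\mathsf h(b)=0$ for $|b|=1,2$. If $b$ is a walk of type (M3) or (M4), then $\mathsf h(b)$ equals its weight.

**Step 3: Cancellation.** A marked motif of type (M1) or (M2) has a natural pairing, whose weight is the weight of the motif. Merge these pairings with those from Step 2, and fix the merged pairing.

The motifs (M1) and (M2) contained in it are pairwise disjoint. Indeed, any one pair determines the type and the value of $l$. Moreover, starting from the earlier step of that pair, the first half of an (M2) ends just before the next step whose partner comes earlier.

Any subset of these motifs may have been marked, with a sign $-1$ for each. So the sum vanishes unless the merged pairing contains none.

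Summing over the marked motifs (M3) and (M4) replaces $\mathsf h(b)$ by
$$\tilde{\mathsf h}(b)=\sum_{\mathcal M}\ \mathsf h\Big(b\setminus\bigcup\mathcal M\Big)\prod_{I\in\mathcal M}\big(-{\rm weight}(I)\big).$$
Here $b$ is the set of unpaired steps on $\{x,y\}$, and $\mathcal M$ runs over disjoint families of such motifs in $b$. This quantity vanishes if $|b|=1,2$, or if $b$ is itself such a motif.

If $|b|=k$, there are at most $2^k$ families $\mathcal M$, and at most $2^k(2k)^j$ pairings with $j$ pairs. Hence (2.1) and $P_{xy}\le\varrho$ give (2.8). The surviving terms correspond exactly to gluings without motifs, equipped with admissible labelings.

**Step 4: Contraction.** At a plain vertex of degree $2$, both passages go from one of its edges to the other. So the vertex can be suppressed. Conversely, any light edge can be subdivided.

Neither operation changes whether a motif is present. For (M2), note that its base vertex contains three positions and is never suppressed. Summing over all subdivisions of a light edge gives $S_e$. ∎

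By Lemma 2.1, $F_\Gamma$ is analytic when all its variables satisfy $|\omega|\le1-\kappa$ with $\kappa\ge K_0/n$. There $|S_e|\le w$ entrywise.

## 3 Analysis of diagram functions

For a diagram $\Gamma$ put
$$k=\sum_ek_e,\qquad{\rm ex}=\sum_e(k_e-2),\qquad\chi=\frac k2-|V|=|E|-|V|+\frac{\rm ex}2,\qquad{\rm wt}(\Gamma)=\prod_{e\ \rm heavy}k_e^{k_e/2}.$$
We call $\chi\in\frac12\mathbb Z$ the *order* of $\Gamma$, and write $\chi_+=\chi\vee0$.

### 3.1 Counting diagrams

**Lemma 3.1.** *For $s$ observables we have $\chi\ge-s$ and $k\le C(1+\chi_+)$. Moreover,*
$$\sum_{\Gamma\text{ of order }\chi}{\rm wt}(\Gamma)\le C\big(C(1+\chi_+)\big)^{\chi_+}.$$

*Proof.* There are at most $s$ components, so $|E|-|V|\ge-s$. Hence $\chi\ge-s$ and ${\rm ex}\le2(\chi+s)$. At most $4s+2\,{\rm ex}$ vertices are not plain, so $2|E|\ge3(|V|-4s-2\,{\rm ex})$. This bounds $|E|$, and then $k=2|E|+{\rm ex}$, by $C(1+\chi_+)$.

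Fix $k$ and put $D=2(k+2s)\ge2|V|$. Let $Y$ be a symmetric $D\times D$ matrix with independent entries distributed as $|\gamma|\iota$. Here $\gamma$ is standard Gaussian, and the independent variable $\iota$ equals $2$ or $-1$ with probabilities $1/3$ and $2/3$.

The entries are centered and sub-Gaussian, and their $j$-th moment is at least $(cj)^{j/2}$ for every $j\ge2$. The standard norm bound [Ver, Section 4.4] gives $\mathbb E\|Y\|^k\le(CD)^{k/2}$.

Each diagram has at least $(D/2)^{|V|}$ injective labelings by $[D]$. A labeled diagram is determined by the resulting walks in $[D]$ together with its pairing. On a pair of labels traversed $j\ge2$ times, the possible pairings contribute total weight at most $(Cj)^{j/2}$. Summing over the lengths $k_i$ of the strands,
$$(D/2)^{|V|}\sum_\Gamma{\rm wt}(\Gamma)\le C^k\sum_{\sum k_i=k}\mathbb E\prod_i\mathbf 1^TY^{k_i}\mathbf 1\le C^kD^{4s}\,\mathbb E\|Y\|^k.$$
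So the sum for this $k$ is at most $C^{k+1}D^\chi$. Now sum over $k\le C(1+\chi_+)$. ∎

### 3.2 Upper bound estimates

For $U\subset V$, let $k(U)$ be the number of steps inside $U$, and let $d(U)$ be the number of edges leaving $U$. A *cluster* is a connected set that no heavy edge leaves. For a cluster put
$$\ell(U)=\tfrac12k(U)-|U|+1=(\text{cycle rank of }U)+\tfrac12\sum_{e\subset U}(k_e-2)\ge0.$$

**Lemma 3.2.** *A cluster containing no strand end satisfies $\ell(U)+d(U)\ge3$.*

*Proof.* We have $d(U)\ge1$, because every component contains a strand end. An even number of step ends meet each vertex of $U$. Hence every edge in $U$ with $k_e$ odd lies on a cycle of such edges.

If $\ell(U)<1$, then $U$ is therefore a tree of light edges. All its degrees are at least $3$, so $d(U)\ge3$.

It remains to exclude $d(U)=1$ with $\ell(U)\in\{1,\frac32\}$. In this case $\sum_{a\in U}(\deg a-2)$ equals twice the cycle rank minus one. Plain vertices contribute at least $1$ each, so only three shapes are possible:

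- one vertex with a light loop;
- one vertex with a triple loop;
- two vertices joined by a quadruple edge.

The edge leaving $U$ carries only two steps, so the steps inside $U$ are consecutive. In each case they form a motif, which is impossible. ∎

A *heavy component* is a connected component of the graph on $V$ formed by the heavy edges; it may be a single vertex. A *root* is a heavy component containing a terminal. Let $R$ be the number of roots. Only light edges leave a root, so by parity each root contains at least two terminals.

Call $\Gamma$ *closed* if it is connected and has no terminal. Call it *rooted* if each of its components has a terminal.

**Proposition 3.3.** *Let $\kappa\le1$ and $B\ge\varrho$ be arbitrary, and put $g=B/\kappa$. Suppose that $\|m\|_\infty\le1$ and that each $|S_e|$ is symmetric and satisfies (2.4). Let $\Gamma$ come from $s_1$ observables $\operatorname{Tr}(G-m)$ and $s_2$ observables $q^*G^2q$. Put ${\rm W}=C^k\,{\rm wt}(\Gamma)(\varrho/B)^{{\rm ex}/2}$.*

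*(i) If $\Gamma$ is closed, then $\chi\ge0$ and $|F_\Gamma|\le{\rm W}\,\kappa^{-2s_1}(N\kappa^2B)\,g^\chi$.*

*(ii) If $\Gamma$ is rooted, then $\chi+R\ge0$ and $|F_\Gamma|\le{\rm W}\,\kappa^{-2s_1-s_2}g^{\chi+R}$.*

*Both bounds hold for the sum of absolute values over all labelings.*

*Proof.* **Step 1: Two trees.** Choose a spanning tree in each heavy component, and let $\mathcal F$ be their union. Contract $\mathcal F$, and in case (ii) merge all roots into one vertex. In the resulting connected graph choose spanning trees $\mathcal T_1,\mathcal T_2$ with $t=|\mathcal T_1\cap\mathcal T_2|$ minimal.

Apply (2.8), and bound each kernel $P$ or $|S_e|$ outside $\mathcal F\cup\mathcal T_1\cup\mathcal T_2$ by $CB$. In each root select two terminals $a_1,a_2$, and bound the other terminal factors by $1$. What remains is $\sum_\eta\sqrt{I_1I_2}$, where
$$I_i=\prod_{e\in\mathcal F}P_{\eta(e)}\prod_{e\in\mathcal T_1\cap\mathcal T_2}|S_e|_{\eta(e)}\prod_{e\in\mathcal T_i\setminus\mathcal T_{3-i}}|S_e|^2_{\eta(e)}\prod_{\rm roots}|q_{\eta(a_i)}|^2.$$
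The edges of $\mathcal F\cup\mathcal T_i$ form a spanning tree in case (i). In case (ii) they form a spanning forest with one root in each tree.

Apply the Cauchy–Schwarz inequality and sum each $I_i$ from the leaves inward. A shared edge costs $C/\kappa$. Each edge outside $\mathcal F\cup\mathcal T_2$ accounts for one factor $CB$. Therefore
$$|F_\Gamma|\le{\rm W}\,N\kappa^{-t}B^{\chi+1}\quad\text{in case (i)},\qquad|F_\Gamma|\le{\rm W}\,\kappa^{-t}B^{\chi+R}\quad\text{in case (ii)}.\tag{3.1}$$

**Step 2: The value of $t$.** The matroid union theorem of Nash-Williams and Edmonds [Sch, Chapter 42] states that the largest union of two forests in a graph with edge set $E'$ has size $\min_{A\subset E'}(|E'\setminus A|+2\operatorname{rank}A)$. Taking the components of a minimizing $A$, we obtain
$$t=2(|\mathcal P|-1)-\tfrac12\sum_{U\in\mathcal P}d(U)$$
for some partition $\mathcal P$ of the contracted graph into connected parts.

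In case (ii), let $U_0$ be the part containing the roots, and put $\ell_0=\frac12k(U_0)-|U_0|+R\ge0$. All other parts, in either case, are clusters of $\Gamma$. Counting steps and vertices part by part gives
$$t-\chi-1=\sum_U\big(3-\ell(U)-d(U)\big)-3\qquad\text{in case (i)},\tag{3.2}$$
$$t-\chi-R=\sum_{U\ne U_0}\big(3-\ell(U)-d(U)\big)-\ell_0-d(U_0)\qquad\text{in case (ii)}.\tag{3.3}$$
If $|\mathcal P|\ge2$, each summand is at most $2$. By Lemma 3.2 it is at most $0$ unless $U$ contains a tie.

**Step 3: Case (i).** Suppose $\chi<0$. Then $\Gamma$ is a tree of light edges, by the parity argument of Lemma 3.2. A closed walk crosses each edge of a tree an even number of times, so no edge is shared by two strands. Hence there is only one strand. The tree then has a leaf other than the tie, and this leaf is plain, a contradiction. Thus $\chi\ge0$.

If $|\mathcal P|=1$, then $t-\chi-1\le-1\le2s_1-3$. Otherwise (3.2) gives the same bound $2s_1-3$. Inserting this in (3.1) proves (i).

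**Step 4: Case (ii).** The spanning forest shows that $\chi+R\ge0$. Suppose that $j$ of the observables $q^*G^2q$ have their tie outside $U_0$. Each of their walks leaves and re-enters $U_0$, and each boundary edge carries two steps. So $d(U_0)\ge j$. Now (3.3) gives
$$t-\chi-R\le2s_1+2j-j\le2s_1+s_2,$$
which proves (ii). ∎

Return to the values (2.3) with $K\ge K_0$. Then $g\le1$ and $N\kappa^2B\le CK^2$. Split an arbitrary diagram into its closed components and its rooted part. This gives
$$n^{-2s_1-s_2}|F_\Gamma|\le C^{k+1}\,{\rm wt}(\Gamma)\,(\varrho/B)^{{\rm ex}/2}\,g^{\chi_+}\qquad\text{when all }|\omega|\le1-\kappa.\tag{3.4}$$

### 3.3 Asymptotics for diagram functions

**Lemma 3.4.** *Let $\delta\to0$, and fix $\Gamma$ and $K\ge K_0$. Then $n^{-2s_1-s_2}(F_\Gamma-F^0_\Gamma)\to0$, uniformly when all variables satisfy $|\omega|=1-K/n$ and $|1-\omega|\le1/10$.*

*Proof.* Here $B\asymp\kappa\asymp1/n$. If $\Gamma$ has a heavy edge, both terms tend to zero by (3.4), since $\varrho/B\to0$.

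Otherwise all labelings are admissible. By Lemma 2.1,
$$|S_e-S_e^0|\le C(\delta/n)\,w^2+|\Theta(m^0m'^0)|\qquad\text{entrywise}.$$
By (2.2) and (2.4), the rows of $|S_e-S_e^0|$ have squared $\ell^2$ norm $o(B)$. By Cauchy–Schwarz their sums are $o(\sqrt{NB})=o(1/\kappa)$. The entries are at most $C\sqrt{\varrho B}+C/(N\kappa)=o(B)$.

Thus the difference satisfies (2.4) with constants tending to zero. Replace the factors $S_e$ and $m$ by $S_e^0$ and $m^0$ one at a time, and apply Proposition 3.3. ∎

## 4 Asymptotic equivalence of mixed moments

### 4.1 Polynomial statistics

A real polynomial $f=f_N$ has *type* $\tau$ if, for a constant $C_f$ and all $0<|\omega|\le1$,
$$|f(\omega+1/\omega)|\le C_f\,(1+n|1-\omega|)^{-6}|\omega|^{-\tau n}.$$
In particular $\deg f\le\tau n$. A *statistic of type $\tau$* is $\operatorname{Tr}f(\widetilde H)$ or $Nq^*f(\widetilde H)q$ for such an $f$.

**Proposition 4.1.** *Let $Z_1,\dots,Z_s$ be statistics of type $\tau$. There is $c>0$, independent of $\tau$, such that $\mathbb E\prod Z_i$ is bounded in $N$ whenever $\tau\delta\le c$. If $\delta\to0$, then*
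$$\mathbb E\prod_iZ_i-\mathbb E\prod_iZ_i^0\to0,\qquad\limsup_N\Big|\mathbb E\prod_iZ_i\Big|\le Ce^{C\tau^{3/2}}\prod_iC_{f_i}.$$

*Proof.* Let $\tilde f(\zeta)=\int_{-2}^\zeta f$. Extracting the coefficient of $1/z$,
$$\operatorname{Tr}f(\widetilde H)=\frac1{2\pi i}\oint f(\zeta)\operatorname{Tr}G\,dz,\qquad q^*f(\widetilde H)q=\frac{1+\alpha_1}{2\pi i}\oint\tilde f(\zeta)\,q^*G^2q\,dz.$$
For $|\omega|\ge1/4$ we have $|dz|\le C|1-\omega||d\omega|$. Integrating from $-1$ to $-|\omega|$ and then along the circle gives
$$|\tilde f(\zeta)|\le CC_f\,n^{-2}(1+n|1-\omega|)^{-4}|\omega|^{-\tau n}.$$
So each statistic integrates $n^{-2}\operatorname{Tr}G$ or $n^{-1}q^*G^2q$ against a kernel. On the circle $|\omega|=1-K/n\ge1/4$, this kernel is at most
$$CC_f\,e^{4\tau K}\,n(1+n|1-\omega|)^{-3}|d\omega|.\tag{4.1}$$

Split $\operatorname{Tr}G=N\omega+\operatorname{Tr}(m-\omega)+\operatorname{Tr}(G-m)$. The first term contributes $(1+\alpha_1)N\int f\,d\mu_{\rm sc}=O(C_f)$, where $\mu_{\rm sc}$ is the semicircle law. By Lemma 2.1 at $K=K_0$, the second contributes $O(C_fe^{C\tau})$. When $\delta\to0$, both differ from their GOE/GUE values by $o(1)$. We may therefore replace $\operatorname{Tr}G$ by $\operatorname{Tr}(G-m)$ and apply Proposition 2.3.

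Only diagrams with at most $\tau n+1$ steps per observable contribute. Hence $\chi\le s(\tau n+1)/2$. For a diagram of order $\chi$, move all contours to
$$K=K_0+\chi_+/(s\tau).$$
This keeps $|\omega|\ge1/4$. By Lemma 3.1, (3.4) and (4.1), the diagrams of order $\chi>0$ contribute at most
$$Ce^{C\tau}\big(C\tau\delta+C\tau^3/\chi^2\big)^\chi\prod_iC_{f_i}.$$
Those with $\chi\le0$ contribute at most $Ce^{C\tau}\prod_iC_{f_i}$.

The series converges uniformly in $N$ when $\tau\delta\le c$, and $\sum_{\chi>0}(C\tau^3/\chi^2)^\chi\le e^{C\tau^{3/2}}$. Lemma 3.4 and dominated convergence finish the proof. ∎

### 4.2 Proof of Theorem 1.3

Put $y_i=n^2(\lambda_i-E_N)/(1+\alpha_1)$, so that $\widetilde H$ has eigenvalues $2+y_i/n^2$. Define
$$\nu_N=\sum_i\delta_{y_i},\qquad\nu_N^q=\sum_iN|q^*\mathbf u_i|^2\delta_{y_i},$$
where $q=Q\mathbf e$ for a fixed unit vector $\mathbf e$. For $t>0$ and $a=\lfloor tn\rfloor$, let
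$$\Phi_t(\omega+1/\omega)=\frac1{2a+1}\sum_{|l|\le a}\omega^l.$$
We have $|\Phi_t|\le|\omega|^{-a}\min\{1,2/((2a+1)|1-\omega|)\}$. So $\Phi_{t_0}^8\Phi_t^j$ has type $8t_0+jt$, with a constant depending only on $t_0$. Locally uniformly in $y$,
$$\Phi_t(2+y/n^2)\to\varphi_t(y):=\frac{\sin(t\sqrt{-y})}{t\sqrt{-y}}.$$

**Step 1: Tails.** At $\zeta=2+y/n^2$ with $|y|>y_0$,
$$|\Phi_t|\le\epsilon\,(1+\Phi_{2t}^2),\qquad\text{where }\epsilon\to0\text{ as }y_0,N\to\infty.\tag{4.2}$$
To see this, consider three ranges.

- If $-2\le\zeta<2$, then $|\Phi_t|\le C/(t\sqrt{y_0})$.
- If $\zeta>2$, then $1\le\Phi_t\le\Phi_{2t}$ and $\Phi_{2t}\ge ct^2y_0$.
- If $\zeta<-2$, then $(2a+1)|\omega|^a|\Phi_t|\in[\frac12,1]$, and likewise for $2t$. Separating the cases $|\omega|^{-a}\le\sqrt n$ and $|\omega|^{-a}>\sqrt n$ gives $\epsilon=O(n^{-1/2})$.

**Step 2: Moment measures.** Let $M_N=\mathbb E[\nu^1\otimes\dots\otimes\nu^s]$, where each $\nu^j$ is $\nu_N$ or some $\nu_N^q$. Proposition 4.1 for $\Phi_{t_0}^8$ with small $t_0$ shows that $M_N$ is locally bounded.

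Let $M$ and $M^0$ be vague limits of $M_N$ and $M_N^0$ along a common subsequence. By Proposition 4.1 and (4.2),
$$\int\prod_j\varphi_{t_0}^8(y_j)\varphi_{t_j}(y_j)\,d(M-M^0)=0\qquad\text{for all }t_0,\dots,t_s>0.$$
With $t=\max_jt_j$ we have $|\varphi_{t_j}|\le1+\varphi_t^2$. So the integral of the absolute value against $M+M^0$ is at most $C_{t_0}e^{Ct^{3/2}}$. We may therefore use Fubini's theorem with the identity
$$\int_0^\infty t^2e^{-t^2/4b}\varphi_t(y)\,dt=2\sqrt\pi\,b^{3/2}e^{by}\qquad(b>0).$$
It follows that $\prod_j\varphi_{t_0}^8(y_j)\,dM$ and $\prod_j\varphi_{t_0}^8(y_j)\,dM^0$ have the same finite Laplace transform on $(0,\infty)^s$. These measures are thus equal. Letting $t_0\to0$ gives $M=M^0$.

**Step 3: Convergence in law.** The GOE/GUE eigenvectors are Haar distributed and independent of the eigenvalues. So in that case the measures converge to $\sum_i\delta_{\mathfrak a_i}$ and $\sum_i|\mathbf e^*\gamma_i|^2\delta_{\mathfrak a_i}$.

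The Airy process is determinantal or Pfaffian with a locally bounded kernel. By Hadamard's inequality, its counts in bounded intervals have all exponential moments. The limiting masses of bounded intervals therefore have some exponential moment, and the limit is determined by its moments.

Step 2 now gives the same joint vague limit in law for $H$. No eigenvalue escapes to $+\infty$, because $\mathbb E\operatorname{Tr}\Phi_1^8(\widetilde H)$ is bounded. The Airy points are simple, so polarization in $\mathbf e$ completes the proof. ∎

## 5 Extension to finite-rank deformations

We first locate the resolvent just outside the spectrum. For $K\in\mathbb N+\frac12$, let $\omega_K=1-K/n$ and $\zeta_K=\omega_K+1/\omega_K$.

**Lemma 5.1.** *Assume (C1)–(C3), and put $Y=q^*(\zeta_K-\widetilde H)^{-1}q-\omega_K$. As $N\to\infty$ and then $K\to\infty$, we have $Y\to0$ in probability. Under (C4), the same holds for $nY$.*

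*Proof.* **Step 1: Polynomial approximation.** The polynomial $\Pi=\Phi_{1/8}^8$ has type $1$, and $\Pi(\zeta_K)\ge ce^{K/2}$ for large $N$. Define the polynomial
$$f(\zeta)=\frac{1-\Pi(\zeta)/\Pi(\zeta_K)}{\zeta_K-\zeta}.$$
The event $\{y_1\le K^2/2\}$ has probability tending to one. On it, replacing $(\zeta_K-\widetilde H)^{-1}$ by $f(\widetilde H)$ changes $Y$ by at most $Cn^2e^{-K/2}q^*\Pi(\widetilde H)q$. By Proposition 4.1, this has expectation $O(e^{-K/2}/n)$.

Let $A(\omega)$ be analytic on $|\omega|\le1-K_0/n$ with $A(0)=0$. For an integer $K'\in[K_0,3n/4]$, the residue theorem gives
$$\mathcal I[A]:=\frac1{2\pi i}\oint fA\,d\zeta=\mathbf 1_{K'<K}\,A(\omega_K)-\frac1{2\pi i}\oint_{|\omega|=1-K'/n}\frac{\Pi(\zeta)A\,d\zeta}{\Pi(\zeta_K)(\zeta_K-\zeta)}.\tag{5.1}$$
On this circle $|\zeta-\zeta_K|\ge|\omega-\omega_K||1-\omega\omega_K|\ge|1-\omega|/(4n)$. So the last term is at most $Ce^{4K'-K/2}\sup|A|$.

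Take $A=q^*mq$ and $K'=K_0<K$. In the last integral we may replace $A$ by $A-1=O(|1-\omega|)$. Lemma 2.1 then gives
$$\mathcal I[q^*mq]=\omega_K+O\big((\delta+K^{-2})/n\big).$$
Since $\alpha_1=o(1/n)$, it remains to bound the real random variable $Z=\mathcal I[q^*(G-m)q]$, where the integral extracts a coefficient as before.

**Step 2: Diagrams.** The moment $\mathbb EZ^2$ is a sum over rooted diagrams with two strands of positive length and no ties. Let $U_1$ be the union of the roots, and put $\ell_1=\frac12k(U_1)-|U_1|+R$. Let $V'$ be the number of other heavy components $U$. By Lemma 3.2,
$$2(\chi+R)=2\ell_1+d(U_1)+\sum_U\big(2\ell(U)+d(U)-2\big)\ge2\ell_1+d(U_1)+V'.\tag{5.2}$$
If $\ell_1=0$, no edge lies inside $U_1$. Both strands then leave it, so $d(U_1)\ge2$. Hence $2\ell_1+d(U_1)\ge2$, unless $\Gamma$ is a single non-loop triple edge. In that exceptional case
$$|F_\Gamma|\le C\varrho^{1/2}\sum_{x,y}P_{xy}|q_x|^3|q_y|\le C\varrho.$$

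In all cases $\chi+R\ge\frac12$. In (3.3), either $d(U_0)\ge1$ or $\ell_0=\chi+R$. So (3.1) gives
$$|F_\Gamma|\le C^k\,{\rm wt}(\Gamma)\,\kappa^{1/2}g^{\chi_+}.\tag{5.3}$$

Now assume (C4). The matrix $\Theta(v)-(P-J)$ is positive semidefinite and at most $2(\Theta-(P-J))$. Hence $\varrho$ and all $w_{xy}$ are at most $C\mathfrak w$, where $\mathfrak w=\delta'/n^2+1/(N\kappa)$ and $\delta'\to0$.

Repeat Step 1 of Proposition 3.3 with $\mathcal T_1=\mathcal T_2$, so that $t=V'$ and $\mathfrak w$ replaces $B$. Outside the exceptional case, (5.2) gives $V'\le2(\chi+R-1)$. Thus in every case
$$|F_\Gamma|\le C^k\,{\rm wt}(\Gamma)\,\mathfrak w\,(n\kappa)^{-2\chi_+}.\tag{5.4}$$

**Step 3: Summation.** Only $\chi\le n$ contributes. Apply (5.1) in both variables with $K'=K_0+\lfloor\chi_+/2\rfloor$, and sum using Lemma 3.1. Estimate (5.3) yields $\mathbb EZ^2\le C\sqrt{K/n}$. Under (C4), estimate (5.4) yields $n^2\mathbb EZ^2\le C(\delta'+1/K)$. ∎

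**Proof of Theorem 1.4.** Define
$$\mathsf M_N(\mathfrak z)=n\big(Q^*(2+\mathfrak z/n^2-\widetilde H)^{-1}Q-I\big),\qquad\nu_N^Q=\sum_iNQ^*\mathbf u_i\mathbf u_i^*Q\,\delta_{y_i}.$$
Then
$$\mathsf M_N(\mathfrak z)-\mathsf M_N(\mathfrak z')=\int\frac{\mathfrak z'-\mathfrak z}{(\mathfrak z-y)(\mathfrak z'-y)}\,d\nu_N^Q(y).\tag{5.5}$$
Let $\mathfrak z_K=n^2(\zeta_K-2)$, which tends to $K^2$.

Assume first (C4). By Lemma 5.1 and polarization, $\mathsf M_N(\mathfrak z_K)+K\to0$ in the iterated limit. Apply (5.5) to $\mathfrak z_K$ and $\mathfrak z_{3K}$; the integrand is positive on $\{y_1\le K^2/2\}$. This gives
$$\Big\|\int_{y<-K^2}y^{-2}\,d\nu_N^Q\Big\|\le C/K$$
with probability tending to one.

So Theorem 1.3 allows us to pass to the limit in (5.5). Jointly with the eigenvalues, and locally uniformly away from the Airy points, $\mathsf M_N$ converges in law to
$$\mathsf M(\mathfrak z)=\lim_{K\to\infty}\Big[-K+\sum_i\Big(\frac1{\mathfrak z-\mathfrak a_i}-\frac1{K^2-\mathfrak a_i}\Big)\gamma_i\gamma_i^*\Big].$$
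The limit in $K$ is in probability, and its law does not depend on the model. Without (C4), the same two uses of (5.5) give $\mathsf M_N/n\to0$.

We now use the standard determinant identity; see [BGN]. With $\tilde\Lambda=\Lambda/(1+\alpha_1)$ and $\zeta=2+\mathfrak z/n^2$, it reads
$$\frac{\det(z-X)}{\det(z-H)}=\det\big(I-\tilde\Lambda-\tilde\Lambda\,\mathsf M_N(\mathfrak z)/n\big).$$
Multiply row $j$ by $n$ if $\tau_j$ is finite, and by $(1-\tilde\Lambda_{jj})^{-1}$ otherwise. Under either hypothesis of the theorem, the determinant converges to that of $(-\tau_j\delta_{jj'}-\mathsf M_{jj'})$, restricted to the indices with finite $\tau_j$. An empty determinant is $1$. The limit is almost surely not identically zero, because $\mathsf M(K^2)+K\to0$ in probability.

By the argument principle, the rescaled eigenvalues of $X$ converge locally to a limit depending only on $\beta$ and the $\tau_j$. This limit has infinitely many points, by interlacing.

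Finally, at $\mathfrak z_K$ we have $z>\lambda_1$ and $\max_ja_j\,\|Q^*GQ\|<1$ with probability tending to one. So $X$ has no eigenvalue above this point, and its top $k$ eigenvalues converge. The same argument applies to the GOE/GUE, which identifies the limit. ∎

## 6 Sharpness of the bubble condition

**Proof of Theorem 1.5(i).** Homogeneity gives $\Delta=0$ and $N\mathcal B=\operatorname{Tr}\Theta^2$. So sufficiency follows from Theorem 1.3.

For necessity, pass to a subsequence with $n\mathcal B\to b>0$. Then $\delta$ is bounded. Let $K$ be a large constant, and put
$$\kappa=\frac Kn,\qquad f=\Phi_{1/K}^8=\sum_l\hat f_l\omega^l,\qquad Z=\operatorname{Tr}f(\widetilde H),\qquad\mathcal V=1+\sum_{i\ge2}\Big(\frac{\kappa\mu_i}{1-\mu_i+\kappa}\Big)^2.$$
Below, constants may depend on $b$ but not on $K$. Separating the cases $1-\mu_i\le\kappa$ and $1-\mu_i>\kappa$ gives $1+c\le\mathcal V\le CK^2$.

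**Step 1: The variance.** By homogeneity, $m$ is a constant vector and $\sum_yw_{xy}^2=N^{-1}\operatorname{Tr}w^2$. Hence (2.4) and (2.5) hold with $B=\mathcal V/(N\kappa^2)$, at $\kappa$ and at every larger value. By (C1), $B\ge\varrho$ for large $N$.

Integrate the diagrams of order $\chi$ over $1-|\omega|=\kappa(1+\chi/16)$. There $\oint|f||dz|\le C^{1+\chi}\kappa^2$ and $g\le C/(K(1+\chi))$.

Diagrams with heavy edges contribute $o(1)$, by dominated convergence. Disconnected light diagrams cancel in the variance. By Lemma 3.1 and Proposition 3.3(i), the connected diagrams with $\chi\ge1$ contribute $O(\mathcal V/K)$.

In a connected light gluing with $\chi=0$ and no motif, both strands run once around the unique cycle, and each reaches its tie along a tail. Summing over the cycle length, the relative position and orientation, and the two tails gives
$$\frac2\beta\,\frac{mm'}{(1-m^2)(1-m'^2)}\sum_{l\ge1}l\,(mm')^l\operatorname{Tr}P^l.$$
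By (2.5), the derivatives of this expression in $m$ and $m'$ are $O(NB\kappa^{-3})$. Since $|m-\omega|\le C/n$, replacing $m,m'$ by $\omega,\omega'$ costs $O(\mathcal V/K)$. Therefore
$$\operatorname{Var}Z=\frac2\beta\sum_{l\ge1}l\hat f_l^2\operatorname{Tr}P^l+O(\mathcal V/K)+o(1).\tag{6.1}$$

The same computation covers the GOE/GUE shifted by $y_*/n^2$, for any fixed $y_*$. Indeed, taking $\alpha_0=-y_*/n^2$ adds only $O(1/n)$ to (2.7). In that case $\operatorname{Tr}P^l=\mathcal V=1$, and the constants depend on $y_*$.

**Step 2: The excess variance.** The sequence $(\hat f_l)$ is the law of a sum of eight independent uniform variables on the integers in $[-1/\kappa,1/\kappa]$. So $\hat f_l\le C\kappa$, and $\hat f_l\ge c\kappa$ for $|l|\le1/\kappa$. Its first and second differences are $O(\kappa^2)$ and $O(\kappa^3)$. For $\mu\ge0$ it follows that
$$\sum_{l\ge2}l\hat f_l^2\mu^l\ge c\Big(\frac{\kappa\mu}{1-\mu+\kappa}\Big)^2.$$
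For $\mu<0$, two summations by parts show that the sum is $O(\kappa^2\mu^2)$. Both $\operatorname{Tr}P$ and $\operatorname{Tr}P^2$ are at most $N\varrho=o(\kappa^{-2})$. So the negative eigenvalues and the term $l=1$ are negligible, and
$$\sum_{l\ge1}l\hat f_l^2(\operatorname{Tr}P^l-1)\ge c(\mathcal V-1)-o(1)\ge c'\mathcal V.$$
For large $K$, (6.1) shows that $\operatorname{Var}Z$ exceeds its value for the shifted GOE/GUE by a positive constant.

**Step 3: Conclusion.** By (4.2), $f\le\epsilon^2\Phi_{1/K}^6(1+\Phi_{2/K}^2)^2$ for $|y|>y_0$. For large $K$, Proposition 4.1 bounds the fourth moments of $Z$ and of the trace of this last polynomial. Hence a vague limit in law of $\nu_N$ determines $\lim\operatorname{Var}Z$.

Suppose that $H$ has an Airy edge, and pass to a subsequence with $n^2(E_N'-E_N)\to y_*\in[-\infty,\infty]$.

- If $y_*=+\infty$, then $\mathbb EZ\to\infty$, contradicting Proposition 4.1.
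- If $y_*=-\infty$, then $\nu_N\to0$ and $\operatorname{Var}Z\to0$, contradicting Step 2.
- If $y_*$ is finite, then $\nu_N$ has the same limit as for the shifted GOE/GUE. This again contradicts Step 2. ∎

**Proof of Theorem 1.5(ii).** The matrix $H$ is a Gaussian vector of dimension $D=O(n^4)$. Put $a=1+n^{-2}$. The density of the law of $aH$ with respect to that of $H$ has second moment $(1-(a^2-1)^2)^{-D/2}=O(1)$. Hence $\mathbb P(aH\in\mathcal A)\le C\,\mathbb P(H\in\mathcal A)^{1/2}$ for every event $\mathcal A$.

Suppose that $H$ has an Airy edge. With high probability $\|H\|^2\ge N^{-1}\operatorname{Tr}H^2\ge1/2$, and $H$ has the same law as $-H$. So $E_N'\ge1/2$ for large $N$.

By [Gus, OR], $\mathfrak a_k+(3\pi k/2)^{2/3}\to0$ in probability as $k\to\infty$. Take
$$\mathcal A=\big\{|n^2(\lambda_k-E_N')+(3\pi k/2)^{2/3}|>1/8\big\}.$$
As $N\to\infty$ and then $k\to\infty$, we have $\mathbb P(H\in\mathcal A)\to0$. The dilation moves $n^2\lambda_k$ by $\lambda_k$, which exceeds $1/3$ with high probability. So $\mathbb P(aH\in\mathcal A)\to1$, a contradiction. ∎

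## 7 Applications and further questions

### 7.1 Applications

**Random band matrices.** Let $P_{xy}=p(x-y)$ on $(\mathbb Z/L\mathbb Z)^d$, with $N=L^d$. Assume, for some $\alpha\in(0,2]$ and all integer frequencies $k\in(-L/2,L/2]^d$, that
$$\max p\le CW^{-d},\qquad1-\hat p(k)\ge c\min\{1,(W|k|/L)^\alpha\}.$$
Let the off-diagonal $\xi_{xy}$ have one fixed sub-Gaussian law and the diagonal ones another. Neither law need be symmetric.

**Corollary 7.1.** *The conclusion of Theorem 1.3 holds if*
$$W\gg\begin{cases}L^{1-d/(3\alpha)},&d<2\alpha,\\ L^{1/3}(\log L)^{1/d},&d=2\alpha,\\ L^{1/3},&d>2\alpha.\end{cases}$$
*If $d\ge5$, the entries are Gaussian and $p$ is supported on $O(W^d)$ sites, then $H$ has an Airy edge if and only if $W\gg L^{1/3}$.*

*Proof.* The model is homogeneous and $\varrho=O(W^{-d})$. By Parseval's identity,
$$\mathcal B\le CW^{-d}+\frac CN\sum_{0<|k|\le L/W}\Big(\frac L{W|k|}\Big)^{2\alpha}.$$
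This is $o(L^{-d/3})$ in each case. Necessity follows from Theorem 1.5(ii). ∎

For $d\ge\alpha$, the result of [LZ25] requires at least $W\gg L^{2/3}$.

**Signed regular graphs.**

**Corollary 7.2.** *Consider a simple $D$-regular graph on $N$ vertices, with $D\gg N^{1/3}$, whose adjacency eigenvalues other than the largest are at most $D^{1-c}$ in absolute value. Let $\sqrt D\,H$ be its adjacency matrix with independent uniform signs. Then the conclusion of Theorem 1.3 holds with*
$$E_N=2-\frac1D+\frac1N\sum_{i\ge2}\frac{\mu_i^3}{1-\mu_i}-\frac2N.$$

*Proof.* Here $t_{\rm mix}=O(1)$ and $\varrho=O(1/D)$, so Remark 1.2 applies. The formula follows from $c_x=-2/D$, $\operatorname{Tr}P=0$ and $\operatorname{Tr}P^2=N/D$. ∎

The eigenvalues of $\sqrt D\,H$ are the new eigenvalues of a random $2$-lift of the graph. The corresponding result in [LZ25] requires $D\ge N^{2/3+\epsilon}$.

### 7.2 Further questions

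1. **A full converse.** We expect Theorem 1.5(i) to hold without the assumption $\mathcal B=O(N^{-1/3})$.
2. **Random centering.** Beyond the bubble threshold, do the eigenvalue gaps remain universal, as they do for sparse matrices [HLY]?
3. **Flatness.** If (C3) or the Markov property fails, the edge should be determined by the vector equation (2.6) rather than by an average. We have not treated this case.
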